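# The thin set, free set and rainbow Ramsey hierarchies are strict

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every computable instance of the free set, thin set or rainbow Ramsey theorem for $n$-tuples has a low$_n$ solution, and that all three hierarchies are strictly increasing over $\mathsf{RCA}_0$. The basis theorem also holds for $\mathsf{RT}^n_{<\infty,\ell}$ when $\ell\ge 1!\,2!\cdots(n-1)!$. For these $\ell$, that principle has exactly the $\Pi^1_1$ consequences of $\mathsf B\Sigma^0_{n+1}$. The Catalan bound of Cholak and Patey, which characterizes cone avoidance, does not suffice for the basis theorem when $n\ge4$.

## 1. Introduction

We write $[X]^n$ for the set of increasing $n$-tuples from $X$, and identify $k$ with $\{0,\dots,k-1\}$. Each of the following principles asserts that an infinite set $H$ exists.

- $\mathsf{TS}^n$ (thin set): given $f:[\mathbb N]^n\to\mathbb N$, we require $f([H]^n)\ne\mathbb N$.
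- $\mathsf{FS}^n$ (free set): given $f:[\mathbb N]^n\to\mathbb N$, we require $f(\vec x)\notin H\setminus\vec x$ for all $\vec x\in[H]^n$.
- $\mathsf{RRT}^n_k$ (rainbow): given $f:[\mathbb N]^n\to\mathbb N$ using each color at most $k$ times, we require $f$ to be injective on $[H]^n$.
- $\mathsf{RT}^n_{k,\ell}$: given $f:[\mathbb N]^n\to k$, we require $|f([H]^n)|\le\ell$.

The statement $\forall k\,\mathsf{RT}^n_{k,\ell}$ is written $\mathsf{RT}^n_{<\infty,\ell}$. Over $\mathsf{RCA}_0$, each principle for $(n+1)$-tuples implies its version for $n$-tuples, and $\mathsf{FS}^n$ implies $\mathsf{TS}^n$ and $\mathsf{RRT}^n_k$ [2, 5, 20].

### Previous results

Ramsey's theorem is equivalent to $\mathsf{ACA}_0$ in every dimension $n\ge3$, so its hierarchy collapses. The principles above are much weaker. Wang [20] proved that $\mathsf{FS}^n$, and $\mathsf{RT}^n_{<\infty,\ell}$ for large $\ell$, admit cone avoidance. Cholak and Patey [4] showed that $\mathsf{RT}^n_{<\infty,\ell}$ admits cone avoidance exactly when $\ell\ge d_{n-1}$, where $d_0,d_1,\ldots=1,1,2,5,14,\ldots$ are the Catalan numbers.

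The main structural question remained open: *are the thin set, free set and rainbow hierarchies strict?* So did a related question: *does every computable instance in dimension $n$ have a low$_n$ solution?* See [14, Question 5.3], [15] and [13, §1.2]. The best results known were the following.

- For $n\ge2$, both $\mathsf{TS}^n$ and $\mathsf{RRT}^n_2$ have computable instances with no $\Sigma^0_n$ solution (Cholak, Giusto, Hirst and Jockusch [2]; Csima and Mileti [5]).
- In dimension $2$ there are low$_2$ solutions (Cholak, Jockusch and Slaman [3]). This separates dimensions $2$ and $3$.
- The rainbow theorem for triples has low$_3$ solutions (Wang [19]).
- Every $\Delta^0_n$ set has an infinite low$_n$ subset of itself or of its complement (Monin and Patey [13]).

To our knowledge, it was open even whether $\mathsf{TS}^3$ implies every $\mathsf{TS}^n$, and whether $\mathsf{FS}^3$ implies every $\mathsf{FS}^n$.

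On the first-order side, $\mathsf{RT}^2_{<\infty,1}$ is $\Pi^1_1$-conservative over $\mathsf B\Sigma^0_3$ (Slaman and Yokoyama [18]). Miyata and Yokoyama [12] recently proved that $\mathsf{RT}^n_{<\infty,\ell}$ implies $\mathsf B\Sigma^0_{n+1}$ for all $n,\ell\geq 1$. They asked whether it fails to imply $\mathsf I\Sigma^0_{n+1}$ when $n\ge3$ and $\ell>d_{n-1}$.

### New results

Put $\ell_1=1$ and $\ell_{n+1}=n!\,\ell_n$. The sequence begins $1,1,2,12,288$.

**Theorem A.** *Let $n\ge1$ and let $P$ have PA degree relative to $Z^{(n-1)}$. There is an $\omega$-model of $\mathsf{WKL}_0+\mathsf{FS}^n+\mathsf{RT}^n_{<\infty,\ell_n}$ which contains $Z$ and in which every set $X$ satisfies $X^{(n-1)}\le_TP$.*

*In particular, every computable instance of $\mathsf{FS}^n$, $\mathsf{TS}^n$, $\mathsf{RRT}^n_k$ or $\mathsf{RT}^n_{<\infty,\ell_n}$ has a low$_n$ solution.*

By the lower bounds above, low$_n$ cannot be improved to low$_{n-1}$ for $n\ge2$.

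**Corollary B.** *For every $n\ge1$, the theory $\mathsf{WKL}_0+\mathsf{FS}^n+\mathsf{RT}^n_{<\infty,\ell_n}$ implies neither $\mathsf{TS}^{n+1}$ nor $\mathsf{RRT}^{n+1}_2$, even in $\omega$-models. Hence the thin set, free set and rainbow Ramsey hierarchies are strictly increasing.*

**Theorem C.** *Let $n,k\ge1$.*

1. *$\mathsf{WKL}_0+\mathsf{FS}^n+\mathsf{RT}^n_{k,\ell_n}$ is $\Pi^1_1$-conservative over $\mathsf{RCA}_0+\mathsf I\Sigma^0_n$.*
2. *$\mathsf{WKL}_0+\mathsf{FS}^n+\mathsf{RT}^n_{<\infty,\ell_n}$ is $\Pi^1_1$-conservative over $\mathsf{RCA}_0+\mathsf B\Sigma^0_{n+1}$.*

Together with [12], this shows that for $\ell\ge\ell_n$ the $\Pi^1_1$ consequences of $\mathsf{RT}^n_{<\infty,\ell}$ are exactly those of $\mathsf{RCA}_0+\mathsf B\Sigma^0_{n+1}$. In particular it does not imply $\mathsf I\Sigma^0_{n+1}$. This answers the question of Miyata and Yokoyama completely for $n=3$, and for all large $\ell$ in every dimension.

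In Section 6 we extend Wang's cone avoidance theorem to all finite jumps. We also show that $\ell_n$ cannot be replaced by $d_{n-1}$ in Theorem A when $n\ge4$.

### Method

In the forcing arguments of [3, 4, 20], a $\Pi^0_1$ fact is forced in two steps. One replaces a complicated coloring by a simple one from a $\Pi^0_1$ class, and then passes to an infinite reservoir that solves the replacement. In higher dimensions such a reservoir is too complex.

We keep the idea of replacement but use no reservoirs. Instead, the replacement becomes a further constraint on the set being built. Its limit coloring must then be replaced in turn, and so on. We prepare all these replacements in advance, indexed by finite sequences of stages. The principle one dimension lower then selects an infinite set of stages on which the constraints are compatible.

This gives a step-up theorem that gains one dimension at the cost of one jump. Passing between a model and a model containing its jumps is a technique used in [1, 7].

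## 2. The step-up theorem

The induction needs an auxiliary tracing principle.

**$\mathsf{TR}^n$.** *Suppose $c:[\mathbb N]^{1+n}\to\mathbb N$ and $b:\mathbb N\to\mathbb N$ satisfy $c(s,\vec t)<b(s)$. Then there are an infinite set $S$ and a sequence $(L_s)_{s\in S}$ of canonically coded finite sets such that $|L_s|\le s+1$ and $c(s,\vec t)\in L_s$ for all $(s,\vec t)\in[S]^{1+n}$.*

The principle $\mathsf{TR}^0$ is trivial, and $\mathsf{TR}^{n+1}$ implies $\mathsf{TR}^n$ by adding a dummy variable. Each of $\mathsf{TR}^n$, $\mathsf{FS}^n$ and $\mathsf{RT}^n_{k,\ell}$ can be applied inside a given infinite set, by transporting the instance along its increasing enumeration. For $\mathsf{TR}^n$ this only improves the bound on $|L_s|$.

**Theorem 2.1.** *For each $n\ge1$, the following is provable in $\mathsf{WKL}_0+\mathsf{TR}^{n-1}$. Suppose $Z'$ exists. Then every $Z$-computable instance of each problem below has a solution $G$ such that $(G\oplus Z)'$ exists:*

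- *(a) $\mathsf{TR}^n$;*
- *(b) $\mathsf{FS}^{n+1}$, provided $\mathsf{FS}^n$ holds;*
- *(c) $\mathsf{RT}^{n+1}_{k,\,n!\ell}$, provided $\mathsf{RT}^n_{k^{n!},\,\ell}$ holds.*

Sections 3 and 4 prove this, working in $\mathsf{WKL}_0+\mathsf{TR}^{n-1}$. A reader interested only in Theorem A and Corollary B may read "exists" as "belongs to a fixed Scott ideal".

## 3. Preparation

### 3.1. A common form for the three problems

In each case we define:

- numbers $r,k\ge1$ and a $Z$-computable coloring $f:[\mathbb N]^{r+1}\to k$;
- $\Pi^0_1(Z)$ classes $\mathcal Q_a\subseteq k^{[\mathbb N]^a}$ for $0\le a\le r+1$, with $f\in\mathcal Q_{r+1}$;
- a $\Pi^0_1(Z)$ class $\mathcal B$ of sets, no finite union of whose members is cofinite.

A coloring of arity $0$ is a single color.

**Case (a).** Let $(c,b)$ be the instance, and put $r=n$ and $k=2$. List all pairs $(s,L)$ with $L\subseteq b(s)$ and $|L|\le s+1$ as $(s(x),L(x))_{x\in\mathbb N}$, without repetition and with $s(x)$ nondecreasing. Put $f(x_0,\dots,x_n)=1$ if

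$$s(x_0)<\dots<s(x_n)\quad\text{and}\quad c(s(x_0),\dots,s(x_n))\notin L(x_0).$$

Put $f=0$ otherwise. If $f$ vanishes on an infinite set $G$, then $G\oplus Z$ computes a solution: keep one pair from $G$ for each first coordinate that occurs.

Let $V\in\mathcal B$ if for every $s$ there is $v<b(s)$ such that $v\notin L(x)$ for all $x\in V$ with $s(x)=s$. Given $V_1,\dots,V_q\in\mathcal B$ and any $s\ge q$, choose such values $v_1,\dots,v_q$. The index of $(s,\{v_1,\dots,v_q\})$ lies in no $V_i$. So the union of the $V_i$ is not cofinite. Note also that a set belongs to $\mathcal B$ if and only if all its finite subsets do.

Let $\mathcal Q_0=\{0\}$. For $a\ge1$, let $h\in\mathcal Q_a$ if

$$\{x<\min\vec x: h(x,\vec x)=1\}\in\mathcal B\qquad\text{for all }\vec x\in[\mathbb N]^{a-1},$$

where $\min\emptyset=\infty$. To see that $f\in\mathcal Q_{n+1}$, fix $x_1,\dots,x_n$ and $s$. Take $v=c(s,s(x_1),\dots,s(x_n))$ if these arguments are increasing, and $v=0$ otherwise.

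**Case (b).** Let $c:[\mathbb N]^{n+1}\to\mathbb N$ be the instance, and put $r=n+1$. The colors are the subsets of $r+1$, with $0$ denoting the empty set. Define

$$f(x_0,\dots,x_r)=\{i\le r: x_i=c(\vec x\setminus\{x_i\})\}.$$

Any set on which $f$ vanishes is free for $c$.

Let $h\in\mathcal Q_a$ if all values of $h$ are subsets of $a$, and $i\notin h(\vec x)\cap h(\vec x')$ whenever $\vec x$ and $\vec x'$ differ exactly in coordinate $i$. Then $f\in\mathcal Q_{r+1}$ and $\mathcal Q_0=\{0\}$. A member of $\mathcal Q_1$ is nonzero at no more than one point, where its value is $\{0\}$. Put $\mathcal B=\{\emptyset\}$.

**Case (c).** Let $f$ be the instance and put $r=n$. Let $\mathcal Q_a$ contain all colorings, and put $\mathcal B=\{\emptyset\}$.

It now suffices to find $K\subseteq k$ and an infinite $G$ such that $f([G]^{r+1})\subseteq K$ and $(G\oplus Z)'$ exists. We need $K=\{0\}$ in cases (a) and (b), and $|K|\le n!\ell$ in case (c).

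### 3.2. Internal colorings and their limits

We use the standard effectively coded Scott ideal; compare [17, §VIII.2].

**Lemma 3.1.** *There is $W=(W_e)_{e\in\mathbb N}$ such that $W_0=Z$, the jump $W'$ exists, and the following holds. From a code for a $\Pi^0_1$ class $\mathcal C\subseteq2^{\mathbb N}$ with finitely many columns of $W$ as parameters, one can compute $e$ such that $W_e\in\mathcal C$ if $\mathcal C\ne\emptyset$.*

*Proof.* List the uniformly oracle-computable trees defining $\Pi^0_1$ classes as $(T_e)_{e\ge1}$, with infinite repetition. Let $W_{<e}$ be $W$ with all columns from $e$ on erased. Require that $W_0=Z$ and that, for all $e\geq 1$ and all $l$, if $T_e^{W_{<e}}$ has a node of length $l$, then $W_e\restriction l$ is such a node.

These conditions define a $\Pi^0_1(Z)$ class. To satisfy those with $e,l\le m$, choose each $W_e$ in turn to extend a node of greatest possible length at most $m$. So the class is nonempty by compactness.

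Now apply the low basis theorem [11]. Its usual proof is a recursion with oracle $Z'$, and is available because $Z'$ exists. ∎

A *space* is a finite product of sets $k^{[\mathbb N]^a}$. Fix, uniformly, a computable surjection from $2^{\mathbb N}$ onto each space. A point is *internal* if it is coded by a column of $W$, and we always present it by the index of that column. An *internal closed set* is a $\Pi^0_1$ subset of a space with finitely many columns as parameters.

The oracle $W'$ decides whether an internal closed set is empty. If it is not, Lemma 3.1 supplies an internal member. Applying this to singletons shows that $f$ is internal, as are sections and components of internal points, uniformly in their indices.

**Lemma 3.2.** *There is a function assigning to each internal coloring $h$ of arity $a+1\le r+1$ a coloring $\partial h$ of arity $a$, such that:*

1. *for any finite list of pairs $(h,\vec x)$, there are arbitrarily large $y$ with $h(\vec x,y)=\partial h(\vec x)$ for every pair on the list;*
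2. *if $h\in\mathcal Q_{a+1}$, then $\partial h\in\mathcal Q_a$.*

The coloring $\partial h$ need not be internal.

*Proof.* Consider the strings $\rho\in 2^t$, for $t\in\mathbb N$, such that:

- $\rho(e)=0$ whenever $e<t$ and $W_e\in\mathcal B$;
- some $y>t$ satisfies $W_e(y)=\rho(e)$ for all $e<t$.

They form a $W'$-computable tree. It is infinite because no finite union of members of $\mathcal B$ is cofinite. Let $U$ be a path.

Given $h$ and $\vec x$, compute indices $e_i$ for the sets $\{y>\vec x:h(\vec x,y)=i\}$, for $i<k$. These sets partition a final segment, so exactly one $i$ has $U(e_i)=1$. Let $\partial h(\vec x)$ be that $i$. Part 1 follows from the definition of the tree.

For part 2, consider case (a) first. If $a=0$, then $h^{-1}(1)\in\mathcal B$, so $\partial h=0$. If $a\ge1$, part 1 shows that each finite subset of $\{x<\min\vec x:\partial h(x,\vec x)=1\}$ is contained in $\{x<\min\vec x:h(x,\vec x,y)=1\}$ for some $y$. Hence the whole set belongs to $\mathcal B$.

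In case (b), for fixed $\vec x$ at most one $y$ has $a\in h(\vec x,y)$. So $\partial h(\vec x)\subseteq a$. Suppose $\vec x,\vec x'$ differ exactly in coordinate $i$, and $i\in\partial h(\vec x)\cap\partial h(\vec x')$. A common $y$ from part 1 then contradicts $h\in\mathcal Q_{a+1}$.

Case (c) is trivial. ∎

### 3.3. Replacing colorings one round at a time

For a point $X$ of a space, $X\restriction N$ denotes its restriction to tuples from $N$. The points with a given restriction form a *cylinder of level $N$*.

**Lemma 3.3.** *Let $\mathcal X_0,\dots,\mathcal X_{r-1}$ be spaces, and let $\mathcal C_i$, for $i<q$, be internal closed subsets of their product. Uniformly in $W'$, one can compute $N$ and finite tables $\phi_0,\dots,\phi_{r-1}$ with the following property. For every point $X=(X_0,\dots,X_{r-1})$,*

$$X_j^*:=\phi_j(X_0\restriction N,\dots,X_j\restriction N)$$

*is an internal point of $\mathcal X_j$, and $X\in\mathcal C_i$ implies $X^*\in\mathcal C_i$ for each $i<q$.*

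It is essential that $X_j^*$ does not depend on the later coordinates of $X$.

*Proof.* We use induction on the standard number $r$. The case $r=0$ is trivial.

For $I\subseteq q$, put $\mathcal C_I=\bigcap_{i\in I}\mathcal C_i$, and let $\mathcal D_I$ be its projection to the first $r-1$ coordinates. By compactness, $\mathcal D_I$ is internal closed, uniformly in $I$. Apply the induction hypothesis to all the $\mathcal D_I$, obtaining $N'$ and $\phi_0,\dots,\phi_{r-2}$.

Suppose a cylinder $O$ of level $N'$ misses $\mathcal C_I$. By compactness, for all large $N$, every cylinder of level $N$ inside $O$ misses some $\mathcal C_i$ with $i\in I$. There are finitely many pairs $(O,I)$, so $W'$ can find one $N\ge N'$ that works for all of them.

Given $X\restriction N$, let $I$ be the set of $i$ such that $\mathcal C_i$ meets this cylinder. By the choice of $N$, some point of $\mathcal C_I$ agrees with $X$ below $N'$. The induction hypothesis therefore gives $(X_0^*,\dots,X_{r-2}^*)\in\mathcal D_I$.

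The fiber of $\mathcal C_I$ over this internal point is a nonempty internal closed set. Let $X_{r-1}^*$ be its member supplied by Lemma 3.1. If $X\in\mathcal C_i$, then $i\in I$, and so $X^*\in\mathcal C_i$. ∎

## 4. Proof of the step-up theorem

A binary string $\sigma$ is *$K$-good* for a coloring $h$ of arity $a$ if $h([\sigma^{-1}(1)]^a)\subseteq K$. For $a=0$ this says that the color $h$ belongs to $K$.

We assume that a computation lasting $t$ steps queries only numbers below $t$. The requirements are

$$E_{2i}=\{\tau:\Phi_i^{\tau\oplus Z}(i)\text{ halts within }|\tau|\text{ steps}\},\qquad E_{2i+1}=\{\tau:|\tau^{-1}(1)|>i\}.$$

### 4.1. Preparing the stages

By recursion on $s$ we define numbers $0=N_{-1}<N_0<N_1<\cdots$ and a replacement operation for each stage $s$. Put

$$\beta_s=r(s+1)(s+r)^r+N_{s-1}+1.$$

A *slot* at stage $s$ is a pair $(j,p)$ with $j<r$ and $p<\beta_s$. An *array* $X$ assigns to each slot $(j,p)$ a $k$-coloring $X_{j,p}$ of arity $r-j$. Its *row* $j$ is $(X_{j,p})_{p<\beta_s}$.

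Let $\mathcal H_s$ be the finite set consisting of $f$ and all internal colorings occurring in the tables of earlier stages. A *question* at stage $s$ is a tuple $(\sigma,K,\mathcal R,A,e)$, where

$$|\sigma|\le N_{s-1},\qquad K\subseteq k,\qquad\mathcal R\subseteq\mathcal H_s,\qquad e\le s,$$

and $A$ is a set of slots. A *witness* for this question in an array $X$ is a string $\tau\in E_e$ extending $\sigma$ that is $K$-good for every member of $\mathcal R$ and every $X_\alpha$ with $\alpha\in A$.

Apply Lemma 3.3, with the rows as coordinates, to the following finitely many internal closed sets:

- $\{X:X_{j,p}\in\mathcal Q_{r-j}\}$, for each slot $(j,p)$;
- $\{X:\sigma\text{ is }K\text{-good for }X_\alpha\}$, for each slot $\alpha$, each $K\subseteq k$ and each $\sigma$ with $|\sigma|\le N_{s-1}$;
- the set of arrays in which a given question has no witness, for each question.

We obtain a number $N$ and an operation $X\mapsto X^*$.

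If a question has a witness in $X^*$, then it has a witness in every array of the level-$N$ cylinder of $X$, since all these arrays have the same replacement. By compactness, the witnesses can be chosen of bounded length. Using $W'$, choose $N_s>N_{s-1}$ larger than $N$ and all these finitely many bounds.

For every array $X$ at stage $s$, we now have the following.

- **(S0)** Row $j$ of $X^*$ is internal, and depends only on rows $0,\dots,j$ of $X\restriction N_s$.
- **(S1)** If $X_{j,p}\in\mathcal Q_{r-j}$, then $X^*_{j,p}\in\mathcal Q_{r-j}$.
- **(S2)** If $|\sigma|\le N_{s-1}$ and $\sigma$ is $K$-good for $X_\alpha$, then it is $K$-good for $X_\alpha^*$.
- **(S3)** If a question has a witness in $X^*$, then it has a witness of length at most $N_s$ in $X$.

Each stage is computed from the earlier ones by a total $W'$-computable function. So the whole sequence exists by primitive recursion.

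### 4.2. Iterated limits of replacements

A *word* over a set is a sequence of at most $r$ **distinct** elements of that set.

We define infinite sets $\mathbb N=S_0\supseteq S_1\supseteq\dots\supseteq S_r$. We also define, uniformly, colorings $g_w\in\mathcal Q_{r-j}$ for the words $w$ of length $j$ over $S_j$. Start with $g_\emptyset=\partial f$.

Suppose $j<r$, and that $S_j$ and the $g_w$ with $|w|=j$ have been defined.

**Lemma 4.1.** *There are an infinite $S_{j+1}\subseteq S_j$ and a sequence of lists $(v^s_{j,p})_{p<\beta_s}$, for $s\in S_{j+1}$, of $k$-colorings of $[N_s]^{r-j}$, with the following property. For every word $w$ of length $j$ over $S_{j+1}\setminus\{s\}$, the restriction $g_w\restriction N_s$ occurs in the list for $s$.*

*Proof.* Let $i\le\min(j,n-1)$ and $(s,\vec t)\in[S_j]^{1+i}$. Consider the words $w$ of length $j$ over $S_j\setminus\{s\}$ whose letters above $s$ are exactly the elements of $\vec t$. Let $c_i(s,\vec t)$ code the set of their restrictions $g_w\restriction N_s$.

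This is a subset of the finite set $k^{[N_s]^{r-j}}$, so its code is bounded by a function of $s$. It has at most $(s+r)^r$ elements.

Apply $\mathsf{TR}^i$ successively to these colorings $c_i$. Discard from each trace all values that do not code a set of at most $(s+r)^r$ such restrictions. The union of the remaining sets at $s$ has at most $r(s+1)(s+r)^r$ elements. It covers every word over the resulting infinite set that omits $s$ and has at most $n-1$ letters above $s$.

Other words occur only in case (b), when $j=n$ and all letters lie above $s$. Then $g_w\in\mathcal Q_1$, so $g_w$ is nonzero at no more than one point.

For a permutation $\pi$ of $n$ and $\vec t\in[S_j]^n$, let $w$ be $\vec t$ arranged in the order $\pi$. Put $\theta_\pi(\vec t)=s$ if $s<\min\vec t$ and $g_w$ is nonzero somewhere in $[N_{s-1},N_s)$. If there is no such $s$, put $\theta_\pi(\vec t)=\min\vec t$.

By $n!$ applications of $\mathsf{FS}^n$, pass to an infinite subset that is free for every $\theta_\pi$. If $s<\vec t$ lie in this subset, then $g_w$ vanishes on $[N_{s-1},N_s)$. So $g_w\restriction N_s$ is one of $N_{s-1}+1$ explicitly known colorings. Add these to the list.

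In all cases the list has at most $\beta_s$ entries. Pad it to length $\beta_s$. ∎

For $s\in S_{j+1}$, define row $j$ of an array $X^s$ by extending each $v^s_{j,p}$ with the color $0$. Rows $0,\dots,j$ of $X^s$ are now fixed. By (S0), so is row $j$ of

$$Y^s:=(X^s)^*.$$

For a word $w$ of length $j$ over $S_{j+1}\setminus\{s\}$, let $\alpha(w,s)$ be the first slot in row $j$ with

$$X^s_{\alpha(w,s)}\restriction N_s=g_w\restriction N_s.\tag{1}$$

Define

$$g_{ws}=\partial\,Y^s_{\alpha(w,s)}.\tag{2}$$

By (S0) and (1), putting $g_w$ itself in this slot would not change the replacement. Hence $Y^s_{\alpha(w,s)}\in\mathcal Q_{r-j}$ by (S1), and $g_{ws}\in\mathcal Q_{r-j-1}$ by Lemma 3.2. This completes the definition, which takes the standard number $r$ of rounds.

### 4.3. Choosing the colors

If $|w|=r$, then $g_w$ is a single color.

In cases (a) and (b), this color is $0$ because $\mathcal Q_0=\{0\}$. Put $S=S_r$ and $K=\{0\}$.

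In case (c), color $\vec t\in[S_r]^n$ by the vector of values $g_w$, where $w$ runs through the $n!$ orderings of $\vec t$. By $\mathsf{RT}^n_{k^{n!},\ell}$, there is an infinite $S\subseteq S_r$ on which at most $\ell$ vectors occur. Let $K$ be the set of their entries, so $|K|\le n!\ell$.

In all cases,

$$g_w\in K\quad\text{for every word }w\text{ of length }r\text{ over }S.\tag{3}$$

From now on, "good" means $K$-good.

### 4.4. Meeting finitely many requirements

Put $u(0)=\min S$. Let $u(e+1)$ be the element of $S$ that comes $1+r^2\sum_{s\le u(e)}\beta_s$ places after $u(e)$. Put $\mu(e)=N_{u(e)}$.

Consider the following conditions on a set $G$.

- $(R_{2i})$ If $\Phi_i^{G\oplus Z}(i)$ halts, then it halts within $\mu(2i)$ steps.
- $(R_{2i+1})$ $G$ has more than $i$ elements below $\mu(2i+1)$.

**Lemma 4.2.** *For every $m$ there is a finite set $G$ that satisfies $f([G]^{r+1})\subseteq K$ and $(R_e)$ for all $e<m$.*

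*Proof.* We perform steps $e=0,\dots,m-1$ at stages $s_0<s_1<\cdots$ in $S$. We maintain a string $\sigma$, a finite set $\mathcal R$ of internal colorings containing $f$, and finite sets $D,B\subseteq S$ of *discarded* and *protected* stages. The invariants are:

- **(I1)** $\sigma$ is good for every member of $\mathcal R$.
- **(I2)** $\sigma$ is good for $g_w$ for every word $w$ over $S\setminus D$.
- **(I3)** $B\cap D=\emptyset$, and each $h\in\mathcal R$ satisfies $\partial h=g_w$ for some recorded word $w$ over $B$.

Initially $\sigma,D,B$ are empty and $\mathcal R=\{f\}$. The invariants hold by (3) and because $g_\emptyset=\partial f$.

*Step $e$.* Let $s=s_e$ be the least element of $S\setminus B$ above all stages used so far. Then $e\le s$ and $\mathcal R\subseteq\mathcal H_s$. The construction below also ensures $s\notin D$ and $|\sigma|\le N_{s-1}$. Put

$$A=\{\alpha(w,s): w\text{ is a word over }S\setminus(D\cup\{s\}),\ |w|<r\}.$$

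By (I2), (1) and (S2),

$$\sigma\text{ is good for }Y^s_\alpha\text{ for every }\alpha\in A.\tag{4}$$

Ask whether the question $(\sigma,K,\mathcal R,A,e)$ has a witness in $Y^s$.

*Suppose it does.* By (S3), it has a witness $\tau$ in $X^s$ with $|\tau|\le N_s$. Replace $\sigma$ by $\tau$, and add $s$ to $D$.

Invariant (I1) holds by the definition of a witness. For (I2), let $w$ be a word avoiding the new set $D$. If $|w|<r$, then $\alpha(w,s)\in A$, so $\tau$ is good for $g_w$ by (1). If $|w|=r$, use (3). Invariant (I3) holds because $s\notin B$.

*Suppose it does not.* Keep $\sigma$ and $D$. For each $\alpha\in A$, add $Y^s_\alpha$ to $\mathcal R$. Choose one word $w$ showing that $\alpha\in A$, record $ws$, and add the letters of $ws$ to $B$.

Invariant (I1) follows from (4), and (I2) is unchanged. Invariant (I3) follows from (2), since $ws$ avoids $D$.

*Odd steps always have a positive answer.* Let $h$ belong to $\mathcal R$ or equal $Y^s_\alpha$ for some $\alpha\in A$. By (I1) and (4), $\sigma$ is good for $h$. By (I3) and (2), $\partial h=g_w$ for a word $w$ over $S\setminus D$. So $\sigma$ is also good for $\partial h$, by (I2).

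Lemma 3.2 gives $y\ge|\sigma|$ such that $h(\vec x,y)=\partial h(\vec x)$ for all these $h$ and all tuples $\vec x$ of the appropriate length from $\sigma^{-1}(1)$. Extend $\sigma$ by zeros and a single $1$ at position $y$. The result is good for every such $h$. Before step $2i+1$ the string has at least $i$ ones, so this extension is a witness.

*The stages satisfy $s_e\le u(e)$.* A step at stage $s$ adds at most $r^2\beta_s$ elements to $B$. If $s_e\le u(e)$, then after step $e$ we have $|B|\le r^2\sum_{s\le u(e)}\beta_s$. So $S\setminus B$ meets $(u(e),u(e+1)]$, and $s_{e+1}\le u(e+1)$.

Let $G=\sigma^{-1}(1)$ after the last step. By (I1), $f([G]^{r+1})\subseteq K$.

If step $e$ had a positive answer, then $G$ has an initial segment in $E_e$ of length at most $N_{s_e}\le\mu(e)$. This gives $(R_e)$.

Suppose step $2i$ had a negative answer. Every sufficiently long initial segment of $G$ extends the string of that step. By (I1), it is good for all colorings named in that question. So it cannot lie in $E_{2i}$. Thus $\Phi_i^{G\oplus Z}(i)$ diverges, and $(R_{2i})$ holds.

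Finally, we check that only $\Sigma^0_1$ induction is needed. The relation "$\alpha\in A$" is $\Sigma^0_1$ in $(\alpha,s,D)$, and these arguments are bounded once $s\le u(m)$. Bounded $\Sigma^0_1$ comprehension and $\Sigma^0_1$ collection give a finite table of this relation, with witnessing words. Given this table, the $m$ steps are a recursion in sets already constructed. The invariants are $\Pi^0_1$ in those sets. ∎

### 4.5. Compactness

The condition $f([G]^{r+1})\subseteq K$ and the conditions $(R_e)$ are uniformly $\Pi^0_1(Z\oplus\mu)$. By Lemma 4.2 and weak König's lemma, some $G$ satisfies all of them.

The odd conditions make $G$ infinite. The even conditions give

$$(G\oplus Z)'\le_TG\oplus Z\oplus\mu,$$

so this jump exists. This proves Theorem 2.1. ∎

## 5. Proofs of the main results

Define

$$\Gamma_n=\mathsf{WKL}_0+\mathsf{TR}^{n-1}+\mathsf{FS}^n+\{\mathsf{RT}^n_{k,\ell_n}:k\in\omega\},\qquad\Gamma_n^+=\Gamma_n+\mathsf{RT}^n_{<\infty,\ell_n}.$$

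**Proposition 5.1.** *Let $(M,\mathcal N)$ be a countable model of $\mathsf{WKL}_0$ containing $Z,Z',\dots,Z^{(n-1)}$. There is $\mathcal M\subseteq\mathcal N$ with $Z\in\mathcal M$ such that $(M,\mathcal M)\models\Gamma_n$ and $X^{(n-1)}\in\mathcal N$ for all $X\in\mathcal M$. If $(M,\mathcal N)\models\mathsf B\Sigma^0_2$, we may require $(M,\mathcal M)\models\Gamma_n^+$.*

*Proof.* For $n=1$, take $\mathcal M=\mathcal N$. Indeed, $\mathsf{RCA}_0$ proves $\mathsf{FS}^1$ [2] and each $\mathsf{RT}^1_{k,1}$, and $\mathsf B\Sigma^0_2$ implies $\mathsf{RT}^1_{<\infty,1}$.

Suppose the result holds for $n$, and $Z^{(n)}\in\mathcal N$. Apply it to $Z'$. We obtain a model $\mathcal N_1\ni Z'$ of $\Gamma_n$, all of whose members have their $(n-1)$st jump in $\mathcal N$.

Build a chain $Z=Z_0\le_TZ_1\le_T\cdots$ of sets in $\mathcal N_1$ with each $Z_i'\in\mathcal N_1$. At each step, join to $Z_i$ a solution of one $Z_i$-computable instance of $\mathsf{WKL}$, $\mathsf{TR}^n$, $\mathsf{FS}^{n+1}$ or $\mathsf{RT}^{n+1}_{k,\ell_{n+1}}$ with $k\in\omega$. The low basis theorem and Theorem 2.1, applied in $(M,\mathcal N_1)$, keep the jump in $\mathcal N_1$. By countability, we can arrange that every instance computable from some $Z_i$ is eventually treated.

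Let $\mathcal M$ consist of the sets that are $\Delta^0_1$ in some $Z_i$. It inherits $\Sigma^0_1$ induction from $\mathcal N_1$. Being a solution is arithmetical, so $(M,\mathcal M)\models\Gamma_{n+1}$. For $X\in\mathcal M$ we have $X'\in\mathcal N_1$, and hence $X^{(n)}\in\mathcal N$.

If $\mathcal N_1\models\Gamma_n^+$, the same construction treats every $k\in M$ and yields $\Gamma_{n+1}^+$. ∎

**Proof of Theorem A.** The set $P$ computes a member of the class in the proof of Lemma 3.1, taken relative to $Z^{(n-1)}$. Its columns form an $\omega$-model $\mathcal N$ of $\mathsf{WKL}_0$ that contains $Z^{(n-1)}$ and consists of $P$-computable sets. Apply Proposition 5.1.

By the low basis theorem, we may choose $P$ with $P'\le_TZ^{(n)}$. Every $X$ in the resulting model then satisfies $(X\oplus Z)^{(n)}\le_TZ^{(n)}$.

For completeness, we recall why the model satisfies the other two principles. Deleting one element from a free set gives a thin set. For an instance of $\mathsf{RRT}^n_k$, order the tuples by their codes. For $1\le i<k$, map $\vec x$ to $\min(\vec y\setminus\vec x)$, where $\vec y$ is the $i$th earlier tuple of the same color. If there is none, map it to $\min\vec x$. A set free for these $k-1$ maps is a rainbow. ∎

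**Proof of Corollary B.** Theorem A gives an $\omega$-model of the stated theory consisting of low$_n$ sets. All its members are therefore $\Delta^0_{n+1}$. By [2, 5], both $\mathsf{TS}^{n+1}$ and $\mathsf{RRT}^{n+1}_2$ have computable instances with no $\Sigma^0_{n+1}$ solution. So both fail in the model, and hence $\mathsf{FS}^{n+1}$ fails too. ∎

**Proof of Theorem C.** Let $\varphi$ be arithmetical, and suppose the base theory does not prove $\forall X\varphi(X)$. Take a countable model of the base theory, with first-order part $M$, containing a set $Z$ such that $\neg\varphi(Z)$.

Under $\mathsf B\Sigma^0_n$, a $\Sigma^0_j$ formula with $\Delta^0_n(Z)$ parameters is equivalent to a $\Sigma^0_{n+j-1}(Z)$ formula, for $j\geq 1$; see [9, Chapter I]. So the $\Delta^0_n(Z)$-definable subsets of $M$ form a model of $\mathsf{RCA}_0$ containing $Z,\dots,Z^{(n-1)}$. In part 2, this model also satisfies $\mathsf B\Sigma^0_2$.

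Every countable model of $\mathsf{RCA}_0$ extends to a countable model of $\mathsf{WKL}_0$ with the same first-order part (Harrington; see [17, §IX.2]). The extension can be chosen to preserve $\mathsf B\Sigma^0_2$ (Hájek [8]).

Apply Proposition 5.1 to such an extension. We obtain a model of $\Gamma_n$, or of $\Gamma_n^+$ in part 2, with first-order part $M$ and containing $Z$. It satisfies $\neg\varphi(Z)$. ∎

## 6. Cone avoidance and the number of colors

### Cone avoidance for every finite jump

Wang [20] proved the following for free sets and $j=0$. Monin and Patey [13] proved the analogue for the pigeonhole principle. The use of the Posner–Robinson theorem is in the spirit of [6].

**Corollary 6.1.** *Let $C\not\le_T\emptyset^{(j)}$, and let $f:[\omega]^n\to\omega$ be arbitrary. There is an infinite $f$-free set $G$ with $C\not\le_TG^{(j)}$. If $f$ has finite range, we may also require $|f([G]^n)|\le\ell_{n+j+1}$.*

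*Proof.* The relativized Posner–Robinson theorem [16] states that if $C\not\le_TA$ and $D\ge_TC\oplus A'$, then some $Y\ge_TA$ satisfies $Y\oplus C\equiv_TY'\equiv_TD$. So there is $Y\ge_T\emptyset^{(j)}$ with $Y\oplus C\equiv_TY'\ge_Tf$. By iterated Friedberg jump inversion, $Y\equiv_TZ^{(j)}$ for some $Z$.

Put $m=n+j+1$. By the limit lemma, there is a $Z$-computable coloring $h$ of $m$-tuples with

$$f(\vec x)=\lim_{y_0}\cdots\lim_{y_j}h(\vec x,y_0,\dots,y_j).$$

We may take $h$ to have finite range if $f$ does. Theorem A gives an infinite $h$-free set $G$ with $(G\oplus Z)^{(m)}\le_TZ^{(m)}$. In the finite case, we may also require $|h([G]^m)|\le\ell_m$.

For $\vec x\in[G]^n$, there is a tuple $\vec y$ from $G$, above both $\vec x$ and $f(\vec x)$, with $h(\vec x,\vec y)=f(\vec x)$. Hence $G$ is $f$-free, and $f([G]^n)\subseteq h([G]^m)$.

If $C\le_TG^{(j)}$, then $(G\oplus Z)^{(j)}\ge_TY\oplus C\equiv_TZ^{(j+1)}$. Taking $m-j$ further jumps contradicts the choice of $G$. ∎

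### The Catalan bound does not suffice

For $n\le3$ we have $\ell_n=d_{n-1}$, so the number of colors in Theorem A is optimal. From dimension $4$ on, the thresholds for cone avoidance and for lowness differ.

**Proposition 6.2.** *For each $n\ge4$ there is a computable instance of $\mathsf{RT}^n_{<\infty,d_{n-1}}$ all of whose solutions $H$ satisfy $H'\ge_T\emptyset''$. In particular, it has no low$_j$ solution for any $j$.*

*Proof.* Put $m=n-1\ge3$, and let $\nu$ be an increasing left-c.e. modulus for $\emptyset'$. Cholak and Patey [4, Theorem 3.17] construct a $\Delta^0_2$ coloring $g:[\omega]^m\to d_m$ such that every infinite set omitting a color computes $\emptyset'$. By its definition, $g$ is constant on the tuples that satisfy $x_{i+1}\ge\nu(x_i)$ for all $i$.

By Jockusch [10], relativized to $\emptyset'$, there is a $\Delta^0_2$ coloring $J:[\omega]^m\to2$ such that every infinite homogeneous set $V$ satisfies $V\oplus\emptyset'\ge_T\emptyset''$.

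Let $f$ be a computable finite coloring of $n$-tuples whose limit in the last coordinate is $(g,J)$. If $f$ takes at most $d_m$ values on an infinite set $H$, then so does $(g,J)$.

If $g$ omits a color on $H$, then $H\ge_T\emptyset'$. Otherwise $g$ takes all $d_m$ values, so $J$ is a function of $g$ on $[H]^m$. In that case $H\oplus\emptyset'$ computes an infinite subset of $H$ that is sparse enough to be $g$-homogeneous, and hence $J$-homogeneous. So $H\oplus\emptyset'\ge_T\emptyset''$. In both cases $H'\ge_T\emptyset''$. ∎

For $n\ge4$, the least $\ell$ for which $\mathsf{RT}^n_{<\infty,\ell}$ has low$_n$ solutions therefore satisfies $d_{n-1}<\ell\le\ell_n$. We have not determined its exact value. For $n=4$ it lies between $6$ and $12$.
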